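\documentclass[reqno,a4paper,10pt]{amsart}
\usepackage{amssymb}
\usepackage[T5]{fontenc}
\usepackage[utf8]{inputenc}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\def\R{\mathbf R}
\def\bn{\mathbf n}
\def\cB{\mathcal B}
\def\cC{\mathcal C}
\def\cE{\mathcal E}
\def\cK{\mathcal K}
\def\cM{\mathcal M}
\def\cN{\mathcal N}
\def\Ca{C^{1/2}}
\def\Cb{C^{1,1/2}}

\begin{document}

\title[Convective instability of gaseous stars]{Linear and nonlinear analysis of the convective instability of gaseous stars with a vacuum boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the non-isentropic Euler--Poisson system, with adiabatic exponent $1<\gamma\le2$, near a spherical star surrounded by vacuum. We prove that Schwarzschild's criterion is necessary for nonlinear stability: if the entropy decreases outwards somewhere, then there are classical solutions of the free boundary problem that start arbitrarily close to the star and acquire a fixed amount of non-spherical kinetic energy. Adapting the operator method used by Nguyễn for the viscous Rayleigh--Taylor problem, we first obtain infinitely many growing modes in each angular degree $l\ge1$. We then show that every small finite combination of growing modes is the linear part of an exact solution which tends to the star as $t\to-\infty$. This solution is the sum of a convergent series of exponentials, and no condition on the growth rates is needed. It follows that every linearly unstable star is nonlinearly unstable.
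\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Stellar convection is the compressible counterpart of the Rayleigh--Taylor instability. Schwarzschild \cite{Sch06} predicted in 1906 that a gas at rest under gravity overturns where its specific entropy decreases with height, and his criterion is still used to locate convection zones in stellar models. Its linear theory has a long history. The relevant modes, called $g$-modes, go back to Cowling \cite{Cow41}. The criterion was derived from Chandrasekhar's variational principle \cite{Cha64} by Lebovitz \cite{Leb66} and by Kaniel and Kovetz \cite{KK67}; see also \cite{Eis69,Mak23} for the spectral problem. Recently, Lin, Wang and Zhu \cite{LWZ26} gave a rigorous linear theory for compactly supported non-isentropic stars. When the criterion is violated, they show that the bottom of the spectrum is negative and obtain the sharp exponential growth of the linearized flow.

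Much less is known for the nonlinear equations. Jang \cite{Jan14} proved the nonlinear instability of the Lane--Emden stars with $6/5<\gamma<4/3$, and Lin and Wu \cite{LW26} have treated more general pressure laws and initial data. Both works concern radial motions of a barotropic gas, and so do not reach convection. The nonlinear Rayleigh--Taylor instability of a smooth inviscid stratification was proved by Guo and Hwang \cite{GH03} for an incompressible fluid without vacuum. To our knowledge, it has remained open whether a star that violates Schwarzschild's criterion is nonlinearly unstable. One obstacle is that the equations are quasilinear and degenerate on a free surface. Another is that there need not be a fastest mode.

We answer this question for the system
\begin{equation}\label{EP}
\begin{cases}
\partial_t\rho+\dv(\rho u)=0,\qquad \partial_ts+u\cdot\nabla s=0,\\
\rho(\partial_tu+u\cdot\nabla u)+\nabla p=-\rho\nabla\Phi,\\
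p=e^s\rho^\gamma,\qquad \Phi=-|x|^{-1}*\rho,
\end{cases}
\end{equation}
where $1<\gamma\le2$. Here $\rho,u,s,p$ are the density, velocity, entropy and pressure of a gas filling a moving bounded domain $\Omega(t)\subset\R^3$, and $\rho=0$ outside $\Omega(t)$.

Our plan is taken from Nguyễn's study \cite{Ngu22} of the viscous Rayleigh--Taylor problem, which builds on \cite{LN22}. There the eigenvalue problem is split into a coercive part $Y_\lambda$, depending on the growth rate $\lambda$, and a buoyancy term. Each eigenvalue of a compact self-adjoint operator $\cM Y_\lambda^{-1}\cM^*$ is monotone in $\lambda$ and produces one growing mode, and finite combinations of these modes then drive the nonlinear instability. We have no viscosity, but compactness is recovered in each angular degree. This gives Theorem \ref{ThmLinear}, a version of a classical statement with the boundary regularity that we need.

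The main results are the nonlinear Theorems \ref{ThmAncient} and \ref{ThmNonlinear}. The usual arguments \cite{GS95,Gre00,Ngu22} truncate an expansion in normal modes and control the error by energy estimates. We sum the whole expansion instead. This is Lyapunov's first method \cite{Lya92}; see \cite{CFL03} for its modern form, and \cite{LZ13} for unstable manifolds of the incompressible Euler equations. Two facts prevent a loss of derivatives. On functions proportional to $e^{\sigma t}$ with $\sigma>0$, the acoustic wave operator is elliptic. Moreover, the $n$-th term has angular degree $O(n)$, so an angular derivative costs no more than a time derivative. The weighted Lagrangian energy and the separate estimate of the curl come from the theory of the physical vacuum \cite{CS12,JM15}, but we use no well-posedness theorem.

Section \ref{SectMain} contains the equations and the statements. Section \ref{SectPrelim} collects compactness and regularity results. The growing modes are constructed in Section \ref{SectLinear} and the nonlinear solutions in Section \ref{SectNonlinear}. Two elementary estimates are proved in the appendix.

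\section{Main results}\label{SectMain}

\subsection{The governing equations}

Set
\[
\alpha=\frac1{\gamma-1}\ge1,\qquad \theta=\big((\alpha+1)e^s\big)^{1/\gamma},\qquad h=(\rho\theta)^{1/\alpha}.
\]
Then $p=h^{\alpha+1}/(\alpha+1)$ and $\nabla p=\rho\theta\nabla h$. A solution of \eqref{EP} is called \emph{classical} if $\Omega(t)$ is transported by $u$, the functions $u,\theta,h$ are $C^1$ up to the boundary, $h>0$ in $\Omega(t)$, and the physical vacuum condition $h=0$, $\nabla h\ne0$ holds on $\partial\Omega(t)$.

Let $r=|x|$, $\hat x=x/r$ and $B=\{r<R\}$. A \emph{star} is a static solution given by radial functions $\theta_0\in C^3(\overline B)$ and $h_0\in C^1(\overline B)$ such that
\begin{equation}\label{Star}
\theta_0>0\text{ on }\overline B,\qquad h_0>0\text{ in }B,\qquad h_0(R)=0,\qquad \theta_0\nabla h_0+\nabla\Phi_0=0.
\end{equation}
We write $Z_0=h_0^\alpha=\rho_0\theta_0$ and $d=R-r$. Since $\rho_0$ is Lipschitz on $\R^3$, we have $\Phi_0,h_0\in C^{2,1/2}(\overline B)$ and $h_0'(R)<0$. Hence $h_0/d$ is positive and Lipschitz on the collar $\cC=\{R/2\le r\le R\}$. The squared buoyancy frequency is
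\[
N^2=-h_0'\theta_0'=\gamma^{-1}\Phi_0's_0'=O(r^2).
\]
The star violates Schwarzschild's criterion if
\begin{equation}\label{Schw}
s_0'(r)<0,\quad\text{that is, } N^2(r)<0,\quad\text{for some } r\in(0,R).
\end{equation}
Such stars are plentiful. For $\gamma>6/5$, the Lane--Emden solution of the differential equation in \eqref{Star}, with constant $\theta_0$, crosses zero transversally. So does the solution with any uniformly close profile $\theta_0$.

We describe the motion by the flow map $\eta(t,x)=x+\xi(t,x)$, $x\in B$. With $(\nabla\eta)_{ij}=\partial_j\eta_i$ and $J=\det\nabla\eta$, put
\[
H=h_0J^{-1/\alpha},\qquad G(x)=\int_B\rho_0(y)\,\mathsf K\big(\eta(x)-\eta(y)\big)\,dy,\qquad \mathsf K(z)=\frac z{|z|^3}.
\]
Define $u,\theta,h$ on $\Omega(t)=\eta(t,B)$ by $u\circ\eta=\partial_t\eta$, $\theta\circ\eta=\theta_0$ and $h\circ\eta=H$. Then the transport equations in \eqref{EP} hold, $G=(\nabla\Phi)\circ\eta$, and the momentum equation becomes
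\begin{equation}\label{Lag}
(\nabla\eta)^T(\partial_t^2\eta+G)+\theta_0\nabla H=0.
\end{equation}

For $\xi$ small in $C^1$ we expand
\[
J^{-1/\alpha}=1-\alpha^{-1}\dv\xi+a(\nabla\xi),\qquad G=\nabla\Phi_0+G_1\xi+\widetilde G,\qquad \widetilde G=\sum_{m\ge2}G_m[\xi,\dots,\xi].
\]
Here $a$ is analytic and vanishes to second order at $0$, and
\[
G_m[\xi_1,\dots,\xi_m](x)=\frac1{m!}\int_B\rho_0(y)\,D^m\mathsf K(x-y)\big[\xi_1(x)-\xi_1(y),\dots,\xi_m(x)-\xi_m(y)\big]\,dy.
\]
An integration by parts gives $G_1\xi=(\xi\cdot\nabla)\nabla\Phi_0+\nabla\phi_\xi$, where $\phi_\xi\in\dot H^1(\R^3)$ solves $\Delta\phi_\xi=-4\pi\dv(\rho_0\xi)$. Thus \eqref{Lag} reads
\begin{equation}\label{Pert}
\partial_t^2\xi+L\xi+\theta_0\nabla(h_0a)=F,\qquad F=-\widetilde G-(\nabla\xi)^T\big(\partial_t^2\xi+G-\nabla\Phi_0\big).
\end{equation}
With $\xi_r=\xi\cdot\hat x$, the linear operator has the two expressions
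\begin{equation}\label{DefL}
L\xi=-\alpha^{-1}\theta_0\nabla(h_0\dv\xi)+\nabla(\xi\cdot\nabla\Phi_0+\phi_\xi)
=\theta_0\nabla q_\xi+N^2\xi_r\hat x+\nabla\phi_\xi,
\end{equation}
where
\[
q_\xi=-\xi\cdot\nabla h_0-\alpha^{-1}h_0\dv\xi=-\alpha^{-1}h_0^{1-\alpha}\dv(Z_0\xi).
\]

\subsection{Main results}

We write $\|f\|_{\rho_0}^2=\int_B\rho_0|f|^2$ and $\|f\|_{p_0}^2=\int_Bp_0|f|^2$, and we denote by $(\cdot,\cdot)$ the scalar product of $\|\cdot\|_{\rho_0}$. H\"older norms are taken on $\overline B$ unless stated otherwise. Let $V$ be the Hilbert space of real vector fields with
\[
\|\xi\|_V^2=\|\xi\|_{\rho_0}^2+\alpha\int_Bh_0^{\alpha-1}q_\xi^2<\infty.
\]
The bilinear form of $L$ on $V$ is
\[
Q(\xi,\zeta)=\alpha\int_Bh_0^{\alpha-1}q_\xi q_\zeta+\int_B\rho_0N^2\xi_r\zeta_r-\frac1{4\pi}\int_{\R^3}\nabla\phi_\xi\cdot\nabla\phi_\zeta.
\]
The star is \emph{linearly unstable} if $Q(\xi,\xi)<0$ for some $\xi\in V$.

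Rotations act on scalar and vector fields. A field has \emph{angular degree $l$} if it lies in the isotypic component of the $(2l+1)$-dimensional representation of $SO(3)$. For scalars, this means that it is a spherical harmonic of degree $l$ on each sphere. The corresponding subspaces $V_l$ of $V$ are mutually orthogonal for both $Q$ and $(\cdot,\cdot)$, and we put $V_{\le k}=\bigoplus_{l\le k}V_l$. A \emph{growing mode} is a pair $(\lambda,\xi)$, with $\lambda>0$ and $\xi\neq0$ in some $V_l$, such that
\[
\lambda^2(\xi,\zeta)+Q(\xi,\zeta)=0\qquad\text{for all }\zeta\in V.
\]

\begin{theorem}\label{ThmLinear}
Every linearly unstable star has a growing mode, and all growing modes belong to $\Cb(\overline B)$. A star is linearly unstable if $\gamma<4/3$ or if \eqref{Schw} holds. In the latter case, for each $l\ge1$ there is an infinite sequence of growing modes of angular degree $l$ whose growth rates decrease to $0$.
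\end{theorem}

Every finite family of these modes is realized by the nonlinear equations.

\begin{theorem}\label{ThmAncient}
Let $(\lambda_j,\xi^j)$, $1\le j\le M$, be growing modes of a star. There is $\epsilon_1>0$ such that, for each $c\in\R^M$ with $\max_j|c_j|\le\epsilon_1$, system \eqref{EP} has a classical solution on $(-\infty,0]$ whose displacement satisfies, for all $i\ge0$ and $t\le0$,
\begin{equation}\label{Asymp}
\Big\|\partial_t^i\Big(\xi(t)-\sum_{j=1}^Mc_je^{\lambda_jt}\xi^j\Big)\Big\|_{\Cb}\le C_i(1+|t|)\max_j\big|c_je^{\lambda_jt}\big|^2.
\end{equation}
The displacement is analytic in $c$, and the centre of mass stays at the origin.
\end{theorem}

In particular, a star satisfying \eqref{Schw} emits families of solutions of arbitrarily large dimension. The instability follows.

\begin{theorem}\label{ThmNonlinear}
Consider a linearly unstable star. There are $\lambda,\epsilon_0,C>0$ with the following property. For every small $\delta>0$, system \eqref{EP} has a classical solution on $[0,T^\delta]$, where $T^\delta=\lambda^{-1}\log(C/\delta)$, whose centre of mass stays at the origin and which satisfies
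\[
\|\xi(0)\|_{\Cb}+\|\partial_t\xi(0)\|_{\Cb}+\|H(0)-h_0\|_{\Cb}\le\delta,\qquad
\int_{\Omega(T^\delta)}\rho|u|^2\ge\epsilon_0.
\]
If \eqref{Schw} holds, the solution can be chosen so that
\begin{equation}\label{NonSph}
\int_{\Omega(T^\delta)}\rho\,|u-u^{\rm s}|^2\ge\epsilon_0
\end{equation}
for every spherically symmetric vector field $u^{\rm s}$.
\end{theorem}

\begin{remark}
The total momentum is zero, so the kinetic energy cannot be removed by a Galilean transformation. The layer in \eqref{Schw} may be arbitrarily thin and the entropy inversion arbitrarily weak. Theorem \ref{ThmNonlinear} also covers every star with $\gamma<4/3$, whatever its entropy profile. The theorems exhibit particular classical solutions, which is what disproves Lyapunov stability. We make no claim about uniqueness for the Cauchy problem, or about nonlinear stability when $s_0'\ge0$.
\end{remark}

\section{Preliminaries}\label{SectPrelim}

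\subsection{Fields of finite angular degree}

A multilinear operation that commutes with rotations sends fields of angular degree at most $k_1,\dots,k_m$ to a field of angular degree at most $k_1+\dots+k_m$. Let $f$ be a scalar of angular degree at most $k$, and rotate it about a fixed axis. The result is a trigonometric polynomial of degree at most $k$ in the angle. Bernstein's inequality therefore gives
\begin{equation}\label{Bern}
\|x\times\nabla f\|\le Ck\|f\|
\end{equation}
in every rotation-invariant Lebesgue or H\"older norm. The Cartesian components of a vector field of angular degree at most $k$ satisfy \eqref{Bern} with $k+1$ in place of $k$.

We denote by $\xi_\tau$ the part of $\xi$ tangent to the spheres, and by $\dv_\tau\xi$ the surface divergence of $\xi_\tau$. Then
\begin{equation}\label{Flux}
\partial_ry=r^2\big(\dv(Z_0\xi)-Z_0\dv_\tau\xi\big),\qquad\text{where } y=r^2Z_0\xi_r.
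\end{equation}

\begin{lemma}\label{LemCompact}
If $\xi\in V_{\le k}$, then $y$ vanishes at $r=R$, $\phi_\xi\in H^2_{\rm loc}(\R^3)$, and
\begin{equation}\label{Start}
|\xi_r|\le C_k\,d^{-\alpha/2}\|\xi\|_V\qquad\text{on }\cC.
\end{equation}
The maps $\xi\mapsto r\sqrt{\rho_0}\,\xi_r\in L^2(B)$ and $\xi\mapsto\nabla\phi_\xi\in L^2(\R^3)$ are compact on $V_{\le k}$.
\end{lemma}

\begin{proof}
We regard $y$ as a function of $r$ with values in a finite-dimensional space. By \eqref{Bern} and \eqref{Flux}, for each small $\epsilon>0$,
\[
\int_\epsilon^R\big(d^{1-\alpha}|\partial_ry|^2+d^{-\alpha}|y|^2\big)\,dr\le C_{k,\epsilon}\|\xi\|_V^2.
\]
As $\alpha\ge1$, this shows that $y\in H^1(\epsilon,R)$. It also forces $y(R)=0$, since $d^{-\alpha}$ is not integrable. The Cauchy--Schwarz inequality gives $|y|\le C_kd^{\alpha/2}\|\xi\|_V$ on $\cC$, which is \eqref{Start}.

The regions $\{r<\epsilon\}$ and $\{d<\epsilon\}$ contribute at most $C_k\epsilon\|\xi\|_V^2$ to $\int r^2\rho_0\xi_r^2$. Between them Rellich's theorem applies to $y$. Hence the first map is compact.

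Because $y(R)=0$, the distribution $\dv(\rho_0\xi)$ on $\R^3$ has no part carried by $\partial B$. It equals $\theta_0^{-1}\dv(Z_0\xi)+Z_0\xi\cdot\nabla\theta_0^{-1}$, which is bounded in $L^2(B)$ by $C\|\xi\|_V$. So $\phi_\xi\in H^2_{\rm loc}$. The second map is compact because $L^2(B)$ embeds compactly in $\dot H^{-1}(\R^3)$.
\end{proof}

\subsection{Regularity up to the vacuum boundary}

For $b>0$ and a function $W$ on $\cC$, let
\[
\mathcal A_bW(x)=d^{-b}\int_r^R(R-r')^{b-1}W(r'\hat x)\,dr'=\int_0^1\tau^{b-1}W\big((R-\tau d)\hat x\big)\,d\tau.
\]
The second formula shows that $\mathcal A_b$ is bounded on $\Ca(\cC)$. We also use the interior $L^p$ and Schauder estimates \cite{GT01} for $\Delta\xi=\nabla\dv\xi-\curl\curl\xi$. They bound $\nabla\xi$ locally, in $L^p$ for $1<p<\infty$ or in $\Ca$, by $\dv\xi$, $\curl\xi$ and $\xi$.

\begin{proposition}\label{PropReg}
Let $\sigma>0$ and $k\ge1$. Let $a$ and $F$ have angular degree at most $k$, with $a,F,\curl F\in\Ca(\overline B)$. Suppose that $\xi\in V_{\le k}$ solves
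\begin{equation}\label{Res}
\sigma^2\xi+L\xi+\theta_0\nabla(h_0a)=F\qquad\text{in }\mathcal D'(B).
\end{equation}
Then $\xi\in\Cb(\overline B)$. With $w=h_0(a-\alpha^{-1}\dv\xi)$ we have
\begin{equation}\label{Curl}
\sigma^2\curl\xi=\curl F-r^{-1}\theta_0'\;x\times\nabla w.
\end{equation}
Moreover, with $X=\|a\|_{\Ca}+\|F\|_{\Ca}+(\sigma^2+k)\|\xi\|_{\Ca}$,
\begin{equation}\label{Schauder}
\|\xi\|_{\Cb}\le C(1+k\sigma^{-2})X+C\sigma^{-2}\|\curl F\|_{\Ca},
\end{equation}
where $C$ depends only on the star.
\end{proposition}

\begin{proof}
The first expression in \eqref{DefL} gives \eqref{Curl}; note that $r^{-1}\theta_0'$ is Lipschitz. Put $q=q_\xi+h_0a=w-\xi\cdot\nabla h_0$. The second expression in \eqref{DefL} and \eqref{Flux} give
\begin{align}
\theta_0\nabla q&=F-\sigma^2\xi-N^2\xi_r\hat x-\nabla\phi_\xi,\label{Gradq}\\
\partial_ry&=r^2Z_0\big(\alpha a-\alpha q/h_0-\dv_\tau\xi\big).\label{Dy}
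\end{align}

\emph{Step 1: the interior.} We know that $\xi,q\in L^2_{\rm loc}(B)$. By \eqref{Bern} and \eqref{Curl}, $\dv\xi$ and $\curl\xi$ are in $L^2_{\rm loc}$, so $\xi\in H^1_{\rm loc}\subset L^6_{\rm loc}$. Since $\nabla\phi_\xi\in L^6_{\rm loc}$, equation \eqref{Gradq} gives $q\in W^{1,6}_{\rm loc}\subset\Ca_{\rm loc}$. The same div--curl argument now yields $\xi\in W^{1,6}_{\rm loc}$, and then $\xi\in\Cb_{\rm loc}(B)$.

\emph{Step 2: H\"older continuity on $\cC$.} In this step, constants may depend on all the data, and $|f|$ is the maximum of $f$ on the sphere of radius $r$. The function $\phi_\xi$ is in $H^2_{\rm loc}(\R^3)$ and has finite angular degree, so $\nabla\phi_\xi\in\Ca(\cC)$ by the one-dimensional Sobolev embedding. The tangential and radial parts of \eqref{Gradq} give
\[
|\xi_\tau|\le C(1+|q|),\qquad|\partial_rq|\le C(1+|\xi_r|).
\]
Suppose that $|\xi_r|\le Cd^{-m}$ with $0\le m\le\alpha/2$. Then $|q|\le Cd^{-m'}$, where $m'=\max(m-\frac12,0)$. Integrating \eqref{Dy} from $r=R$, where $y=0$, we get $|\xi_r|\le Cd^{-m'}$. Starting from \eqref{Start}, finitely many such steps show that $\xi$ is bounded and $q$ is Lipschitz.

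The tangential part of \eqref{Gradq} now gives $\xi_\tau\in\Ca(\cC)$. So \eqref{Dy} has the form $\partial_ry=d^{\alpha-1}W$ with $W\in\Ca(\cC)$, and
\[
\xi_r=-\frac{d^\alpha}{r^2Z_0}\,\mathcal A_\alpha W\in\Ca(\cC).
\]
Thus $X<\infty$.

\emph{Step 3: the estimate.} From now on, constants depend only on the star. The Schauder estimate for the Newtonian potential gives $\|\nabla\phi_\xi\|_{\Ca}\le C\|\xi\|_{\Ca}$. Hence $\|\nabla q\|_{\Ca}\le CX$ by \eqref{Gradq}. Differentiate $Z_0w=Z_0q+r^{-2}h_0'y$ and use \eqref{Dy}. The two terms containing $q/h_0$ cancel, and we obtain
\[
\partial_r(Z_0w)=Z_0W_1,\qquad W_1=\partial_rq+h_0'(\alpha a-\dv_\tau\xi)+r^2(r^{-2}h_0')'\xi_r.
\]
By \eqref{Bern}, $\|W_1\|_{\Ca(\cC)}\le CX$. As $Z_0w$ vanishes at $r=R$,
\[
\frac w{h_0}=-\Big(\frac d{h_0}\Big)^{\alpha+1}\mathcal A_{\alpha+1}\big(d^{-\alpha}Z_0W_1\big),
\]
so $\|w/h_0\|_{\Ca(\cC)}\le CX$. In particular $|q|\le CX$ on $\cC$, and the bound on $\nabla q$ gives $\|q\|_{\Ca}\le CX$. Since $h_0$ is bounded below off $\cC$, we conclude that $\|w/h_0\|_{\Ca}\le CX$. Therefore
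\[
\|\dv\xi\|_{\Ca}\le CX,\qquad\|\curl\xi\|_{\Ca}\le\sigma^{-2}\big(\|\curl F\|_{\Ca}+CkX\big).
\]
On $\{r\le3R/4\}$, \eqref{Schauder} follows from the interior estimate. On $\cC$ it follows from \eqref{Bern} and the identity
\[
\partial_r\xi_i=\hat x_i\dv\xi+(\curl\xi\times\hat x)_i+r^{-1}\sum_j(x_j\partial_i-x_i\partial_j)\xi_j.\qedhere
\]
\end{proof}

\subsection{Interpolation and the gravitational field}

Fix $\nu=10+2\alpha$. The next two lemmas are proved in the appendix.

\begin{lemma}\label{LemInterp}
For $\epsilon>0$, $n\ge1$ and $\xi\in C^1(\overline B)$,
\[
n^2\|\xi\|_{\Ca}\le\epsilon\|\xi\|_{C^1}+C_\epsilon n^\nu\|\xi\|_{\rho_0}.
\]
\end{lemma}

\begin{lemma}\label{LemGrav}
There is $C$ such that, for all $m\ge1$ and $j\ge1$,
\begin{align*}
\|G_m[\xi_1,\dots,\xi_m]\|_{\Ca}&\le C^m\prod_{i=1}^m\|\xi_i\|_{C^1},\\
\|G_m[\xi_1,\dots,\xi_m]\|_{\rho_0}&\le C^m\big(j^{-\nu}\|\xi_1\|_{C^1}+j\|\xi_1\|_{\rho_0}\big)\prod_{i=2}^m\|\xi_i\|_{C^1}.
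\end{align*}
\end{lemma}

\section{Linear instability}\label{SectLinear}

\subsection{A family of compact self-adjoint operators}

Write $N^2=(N^2)_+-(N^2)_-$. For $\lambda>0$ set
\begin{gather*}
\cB_\lambda(\xi,\zeta)=\lambda^2(\xi,\zeta)+\alpha\int_Bh_0^{\alpha-1}q_\xi q_\zeta+\int_B\rho_0(N^2)_+\xi_r\zeta_r,\\
\cM\xi=\Big(\sqrt{\rho_0(N^2)_-}\;\xi_r,\ (4\pi)^{-1/2}\nabla\phi_\xi\Big)\in L^2(B)\times L^2(\R^3).
\end{gather*}
Then
\begin{equation}\label{Split}
\lambda^2(\xi,\zeta)+Q(\xi,\zeta)=\cB_\lambda(\xi,\zeta)-\langle\cM\xi,\cM\zeta\rangle.
\end{equation}
The form $\cB_\lambda$ is coercive, so it defines an isomorphism $Y_\lambda$ from $V_l$ onto its dual. By Lemma \ref{LemCompact}, $\cM$ is compact on $V_l$. Hence $S_\lambda=\cM Y_\lambda^{-1}\cM^*$ is compact, self-adjoint and nonnegative. Its positive eigenvalues are the positive terms of the sequence
\begin{equation}\label{MinMax}
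\mu_j(\lambda)=\max_{W\subset V_l,\ \dim W=j}\ \min_{\xi\in W\setminus\{0\}}\frac{\|\cM\xi\|^2}{\cB_\lambda(\xi,\xi)},
\end{equation}
which tends to $0$ as $j\to\infty$.

\begin{lemma}\label{LemRoot}
Suppose that $Q$ is negative definite on a $j$-dimensional subspace of $V_l$. Then the equation $\mu_j(\lambda)=1$ has a unique root $\lambda_j>0$, and $\lambda_j$ is the rate of a growing mode in $V_l$.
\end{lemma}

\begin{proof}
For $\lambda<\lambda'$ and $\xi\ne0$ we have $\cB_\lambda(\xi,\xi)<\cB_{\lambda'}(\xi,\xi)\le(\lambda'/\lambda)^2\cB_\lambda(\xi,\xi)$. By \eqref{MinMax}, $\mu_j$ is continuous, and strictly decreasing where it is positive. Since $\|\cM\xi\|\le C\|\xi\|_{\rho_0}$, we have $\mu_j(\lambda)\le C\lambda^{-2}$. The hypothesis and \eqref{Split} give $\mu_j(\lambda)>1$ for small $\lambda$. So there is a unique root.

If $S_{\lambda_j}v=v\ne0$, then $\xi=Y_{\lambda_j}^{-1}\cM^*v$ satisfies $\cM\xi=v$ and $Y_{\lambda_j}\xi=\cM^*\cM\xi$. By \eqref{Split} and the orthogonality of the spaces $V_l$, it is a growing mode.
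\end{proof}

\subsection{Proof of Theorem \ref{ThmLinear}}

If $Q$ takes a negative value on $V$, it does so on some $V_l$, and Lemma \ref{LemRoot} gives a growing mode. Its regularity is Proposition \ref{PropReg} with $a=0$ and $F=0$.

For the field $\xi=x$, comparing Laplacians shows that $x\cdot\nabla\Phi_0+\phi_\xi=-\Phi_0$. Hence $L\xi=(3\gamma-4)\nabla\Phi_0$ by \eqref{DefL}, and $Q(\xi,\xi)=(3\gamma-4)\int\rho_0r\Phi_0'$. This is negative if $\gamma<4/3$.

Assume \eqref{Schw}, and let $I\subset(0,R)$ be an open interval on which $N^2<0$. Let $Y(\hat x)$ be a spherical harmonic of degree $l\ge1$. For $\chi\in C_c^\infty(I)$ put
\[
\xi=Z_0^{-1}\curl\big(\chi(r)\,x\times\nabla Y\big)\in V_l.
\]
Then $q_\xi=0$ and $\xi_r=-l(l+1)\chi Y/(rZ_0)$, so $Q(\xi,\xi)<0$ whenever $\chi\ne0$. Lemma \ref{LemRoot} thus applies for every $j$. The roots $\lambda_j$ are nonincreasing because $\mu_{j+1}\le\mu_j$. They tend to $0$ because $\mu_j(\lambda)\to0$ for each fixed $\lambda>0$. \qed

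\section{Nonlinear instability}\label{SectNonlinear}

Fix the modes of Theorem \ref{ThmAncient}. Let $\ell\ge1$ bound their angular degrees, and let $\lambda_*=\min_j\lambda_j$. In this section, constants depend only on the star and on these modes.

\subsection{The formal series}

For a multi-index $\bn\in\mathbf N^M$ we write $n=|\bn|$ and $\sigma_\bn=\sum_jn_j\lambda_j$, so that $\lambda_*n\le\sigma_\bn\le Cn$. We seek
\begin{equation}\label{Series}
\xi(t)=\sum_{n\ge1}c^\bn e^{\sigma_\bn t}\xi_\bn(t),
\end{equation}
where each $\xi_\bn$ is a polynomial in $t$, and the terms with $n=1$ are the given modes. The polynomials allow for resonances, that is, for $\sigma_\bn$ being itself a growth rate.

For any expression $f$ built from $\xi$, let $f_\bn$ be the coefficient of $c^\bn e^{\sigma_\bn t}$. Writing $\sigma=\sigma_\bn$ and $\cE=2\sigma\partial_t+\partial_t^2$, equation \eqref{Pert} becomes
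\begin{equation}\label{Order}
\sigma^2\xi_\bn+L\xi_\bn+\theta_0\nabla(h_0a_\bn)=F_\bn-\cE\xi_\bn.
\end{equation}
Here $a_\bn$ and $F_\bn$ involve only terms of order less than $n$.

The field $(\nabla\eta)^TG=\nabla(\Phi\circ\eta)$ is a gradient whenever $\xi$ is small in $C^1$, and it depends analytically on $\xi$ by Lemma \ref{LemGrav}. So each of its Taylor coefficients is curl free. Consequently, order by order,
\begin{equation}\label{CurlF}
\curl F=-\sum_i\nabla\partial_t^2\xi_i\times\nabla\xi_i.
\end{equation}

\begin{lemma}\label{LemFormal}
Equations \eqref{Order} have solutions $\xi_\bn$ of degree at most $n-1$ in $t$, whose coefficients belong to $\Cb(\overline B)$ and have angular degree at most $n\ell$.
\end{lemma}

\begin{proof}
We argue by induction, the case $n=1$ being Theorem \ref{ThmLinear}. Let $n\ge2$. By the induction hypothesis, Lemma \ref{LemGrav} and \eqref{CurlF}, the polynomials $a_\bn$, $F_\bn$ and $\curl F_\bn$ have degree at most $n-2$ in $t$. Their coefficients lie in $\Ca$ and have angular degree at most $k=n\ell$. Thus
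\[
f:\zeta\mapsto(F_\bn,\zeta)+\int_Bh_0a_\bn\dv(Z_0\zeta)
\]
is a polynomial with values in $V'$, and it annihilates $V_l$ for $l>k$.

Let $T:V_{\le k}\to V_{\le k}'$ be the operator of the form $\sigma^2(\cdot,\cdot)+Q$. By \eqref{Split} and Lemma \ref{LemCompact}, it is symmetric and is a compact perturbation of an isomorphism. So its kernel $\cK$ is finite-dimensional. Moreover, $T$ maps the $(\cdot,\cdot)$-orthogonal complement of $\cK$ isomorphically onto the annihilator of $\cK$.

We solve $(T+\cE)\xi_\bn=f$ separately on these two parts. On the complement we use a Neumann series, which is finite since $\cE$ lowers the degree in $t$. On $\cK$ we use that $\cE=\partial_t(2\sigma+\partial_t)$ maps the polynomials of degree at most $n-1$ onto those of degree at most $n-2$. This gives a solution of \eqref{Order}. Finally, Proposition \ref{PropReg} applies to the coefficients of $\xi_\bn$ one after another, starting from the highest power of $t$.
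\end{proof}

We also need the equation in conservative form. Let
\[
J^{-1/\alpha}(\nabla\eta)^{-T}=I-\alpha^{-1}(\dv\xi)I-(\nabla\xi)^T+A(\nabla\xi),
\]
where $A$ is analytic and vanishes to second order. By \eqref{Lag}, the coefficients of $H$ are $C^1$ in $B$. Hence so are those of $P=H^{\alpha+1}/(\alpha+1)=p_0J^{-\gamma}$, and $\nabla P=Z_0J^{-1}\nabla H$ as formal series. Multiply \eqref{Lag} by $\rho_0(\nabla\eta)^{-T}$. Piola's identity $\dv(P\operatorname{cof}\nabla\eta)=(\operatorname{cof}\nabla\eta)\nabla P$ holds in distributions for $C^1$ functions, and it gives
\begin{equation}\label{Cons}
\rho_0(\partial_t^2\eta+G)+\dv\big(p_0J^{-1/\alpha}(\nabla\eta)^{-T}\big)=0.
\end{equation}
At order $\bn$ this reads
\begin{equation}\label{ConsOrder}
\rho_0(\sigma^2+G_1)\xi_\bn-\dv\Big(p_0\big(\alpha^{-1}(\dv\xi_\bn)I+(\nabla\xi_\bn)^T\big)\Big)
=-\dv(p_0A_\bn)-\rho_0\big(\widetilde G_\bn+\cE\xi_\bn\big).
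\end{equation}

\subsection{Convergence of the series}

Let $0<\kappa\le\min(1,\lambda_*)$ be a number to be chosen. We extend each norm to polynomials $f=\sum_jf_jt^j$ by $\|f\|=\sum_j\kappa^{-j}\|f_j\|$. Linear and multilinear estimates extend with the same constants. If $f$ has degree less than $n$, then
\begin{equation}\label{Poly}
\|\partial_tf\|\le\kappa n\|f\|,\qquad\|\cE f\|\le C\kappa n^2\|f\|,\qquad\|f(t)\|\le\max(1,\kappa|t|)^{n-1}\|f\|.
\end{equation}
Constants are independent of $\kappa$ until $\kappa$ is fixed. Define
\begin{gather*}
e_\bn=n\|\xi_\bn\|_{\rho_0}+\|\nabla\xi_\bn\|_{p_0},\qquad b_\bn=\|\xi_\bn\|_{\Cb}+n^\nu e_\bn,\\
\cN_\bn=\sum_{m\ge2}C_0^m\sum_{\bn_1+\dots+\bn_m=\bn}b_{\bn_1}\cdots b_{\bn_m},
\end{gather*}
where the inner sum runs over nonzero multi-indices.

\begin{lemma}\label{LemSources}
If $C_0$ is large enough, then for all $n\ge2$,
\begin{gather}
\|a_\bn\|_{\Ca}+\|F_\bn\|_{\Ca}+n^{-2}\|\curl F_\bn\|_{\Ca}\le\cN_\bn,\label{Low}\\
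n^\nu\Big(\|a_\bn\|_{p_0}+\|A_\bn\|_{p_0}+n^{-2}\|\curl F_\bn\|_{p_0}+\|\widetilde G_\bn\|_{\rho_0}\Big)\le\cN_\bn.\label{High}
\end{gather}
\end{lemma}

\begin{proof}
The $m$-linear parts of $a$ and $A$ have norm at most $C^m$, and $\Ca$ is an algebra. By \eqref{Poly} and Lemma \ref{LemInterp}, the factor $\partial_t^2\xi$ in $F$ satisfies
\[
\|(\partial_t^2\xi)_{\bn_1}\|_{\Ca}\le C|\bn_1|^2\|\xi_{\bn_1}\|_{\Ca}\le Cb_{\bn_1}.
\]
In \eqref{CurlF}, the two time derivatives cost at most $Cn^2$. Together with the first bound of Lemma \ref{LemGrav}, this proves \eqref{Low}.

For \eqref{High}, consider an $m$-linear term, and let $j=|\bn_i|$ be its largest order. Then $n^\nu\le m^\nu j^\nu\le C^mj^\nu$. In $a$, $A$ and $\curl F$, we estimate the factor of order $j$ by $\|\nabla\xi_{\bn_i}\|_{p_0}\le j^{-\nu}b_{\bn_i}$, and the other factors in $L^\infty$. In $\widetilde G$ we use the symmetry of $G_m$ and the second bound of Lemma \ref{LemGrav}, noting that
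\[
j^{-\nu}\|\xi_{\bn_i}\|_{C^1}+j\|\xi_{\bn_i}\|_{\rho_0}\le Cj^{-\nu}b_{\bn_i}.\qedhere
\]
\end{proof}

\begin{proposition}\label{PropKey}
There are $\kappa$, $n_0$ and $C_1$ such that $b_\bn\le C_1\cN_\bn$ for all $n\ge n_0$.
\end{proposition}

\begin{proof}
\emph{Step 1: the weighted norm.} Take one coefficient $\zeta$ of the polynomial $\xi_\bn$. Test the corresponding coefficient of \eqref{ConsOrder} with $\zeta$. There is no boundary term, since $\zeta\in C^1(\overline B)$ and $p_0=O(d^2)$. We have
\[
\sum_{i,j}\partial_i\zeta_j\,\partial_j\zeta_i=|\nabla\zeta|^2-|\curl\zeta|^2,\qquad\|G_1\zeta\|_{\rho_0}\le C\|\zeta\|_{\rho_0}.
\]
Let $A'$ and $W'$ be the corresponding coefficients of $A_\bn$ and $\widetilde G_\bn+\cE\xi_\bn$. Dropping the nonnegative term $\alpha^{-1}\|\dv\zeta\|_{p_0}^2$, we find
\[
(\sigma^2-C)\|\zeta\|_{\rho_0}^2+\|\nabla\zeta\|_{p_0}^2\le\|\curl\zeta\|_{p_0}^2+\|A'\|_{p_0}\|\nabla\zeta\|_{p_0}+\|W'\|_{\rho_0}\|\zeta\|_{\rho_0}.
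\]
For large $n$ we apply Young's inequality, take square roots and sum over the coefficients. With \eqref{Poly} and \eqref{High}, this gives
\[
e_\bn\le C\big(\|\curl\xi_\bn\|_{p_0}+n^{-\nu}\cN_\bn+\kappa e_\bn\big).
\]
Next we use \eqref{Curl}, with $F_\bn-\cE\xi_\bn$ in place of $F$, and \eqref{Bern} with $k=n\ell$:
\begin{align*}
\|\curl\xi_\bn\|_{p_0}&\le Cn^{-2}\|\curl F_\bn\|_{p_0}+C\kappa\|\nabla\xi_\bn\|_{p_0}+Cn^{-1}\big(\|a_\bn\|_{p_0}+\|\nabla\xi_\bn\|_{p_0}\big)\\
&\le Cn^{-\nu}\cN_\bn+C(\kappa+n^{-1})e_\bn.
\end{align*}
For $\kappa$ small and $n$ large, the terms in $e_\bn$ are absorbed, and
\begin{equation}\label{EnergyDone}
n^\nu e_\bn\le C\cN_\bn.
\end{equation}

\emph{Step 2: the H\"older norm.} Apply \eqref{Schauder} to each coefficient of \eqref{Order}, with $k=n\ell$. As $k\sigma^{-2}\le C$, estimates \eqref{Poly} and \eqref{Low} give
\[
\|\xi_\bn\|_{\Cb}\le C\cN_\bn+Cn^2\|\xi_\bn\|_{\Ca}+C\kappa\|\xi_\bn\|_{\Cb}.
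\]
We now fix $\kappa$ small enough for Step 1 and for the absorption of the last term. By Lemma \ref{LemInterp} with a small $\epsilon$,
\[
\|\xi_\bn\|_{\Cb}\le C\cN_\bn+Cn^\nu\|\xi_\bn\|_{\rho_0}.
\]
Together with \eqref{EnergyDone}, this proves the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{ThmAncient}}

For $\epsilon>0$ let $X_k=\sum_{1\le n\le k}\epsilon^nb_\bn$. By Proposition \ref{PropKey}, for $k>n_0$,
\[
X_k\le X_{n_0}+C_1\sum_{m\ge2}(C_0X_{k-1})^m.
\]
Choose $\tau>0$ with $C_1\sum_{m\ge2}(2C_0\tau)^m\le\tau$, and then $\epsilon$ with $X_{n_0}\le\tau$. By induction, $X_k\le2\tau$ for all $k$. Hence
\begin{equation}\label{Sum}
\sum_{n\ge1}\epsilon^n\|\xi_\bn\|_{\Cb}<\infty.
\end{equation}

Let $\max_j|c_j|\le\epsilon_1\le\epsilon/2$ and $t\le0$. Put $z(t)=\max_j|c_je^{\lambda_jt}|$. Since $\kappa\le\lambda_*$, we have $z(t)\max(1,\kappa|t|)\le\epsilon_1$. By \eqref{Poly}, for $n\ge2$,
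\[
\big\|\partial_t^i\big(c^\bn e^{\sigma_\bn t}\xi_\bn(t)\big)\big\|_{\Cb}\le(Cn)^i(1+|t|)\,z(t)^2\,\epsilon_1^{n-2}\,\|\xi_\bn\|_{\Cb}.
\]
In view of \eqref{Sum}, the series \eqref{Series} and all its time derivatives converge absolutely in $\Cb$. The sum is analytic in $c$ and satisfies \eqref{Asymp}.

If $\epsilon_1$ is small enough, the series for $H$ and $G$ converge absolutely in $\Ca$ as well. So \eqref{Lag} holds in distributions. It then shows that $\nabla H\in\Ca$, and that
\begin{equation}\label{Hbound}
\|H-h_0\|_{\Cb}\le C\big(\|\xi\|_{\Cb}+\|\partial_t^2\xi\|_{\Ca}\big).
\end{equation}
For small $\epsilon_1$, the map $\eta(t)$ is a $\Cb$ diffeomorphism of $\overline B$ onto its image. Moreover $H>0$ in $B$, while $H=0$ and $\nabla H\ne0$ on $\partial B$. Hence we have a classical solution of \eqref{EP}.

Finally, integrate \eqref{Cons} over $B$. As $\mathsf K$ is odd, $\int\rho_0G=0$, and so $\int\rho_0\partial_t^2\xi=0$. Letting $t\to-\infty$ gives $\int\rho_0\xi=0$ for all $t$. \qed

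\subsection{Proof of Theorem \ref{ThmNonlinear}}

Take a growing mode $(\lambda,\xi^1)$ from Theorem \ref{ThmLinear}, of angular degree $l\ge1$ if \eqref{Schw} holds. Apply Theorem \ref{ThmAncient} with $M=1$ and a small $c>0$, independent of $\delta$. By \eqref{Asymp} and \eqref{Hbound},
\[
\|\xi(t)\|_{\Cb}+\|\partial_t\xi(t)\|_{\Cb}+\|H(t)-h_0\|_{\Cb}\le Ce^{\lambda t}\qquad(t\le0).
\]
The right-hand side equals $\delta$ at $t=-T^\delta$. At $t=0$ we have $\partial_t\xi=c\lambda\xi^1+O(c^2)$ uniformly. So, for small $c$,
\[
\int_{\Omega(0)}\rho|u|^2=\|\partial_t\xi(0)\|_{\rho_0}^2\ge\tfrac12c^2\lambda^2\|\xi^1\|_{\rho_0}^2.
\]

Suppose that $l\ge1$. Choose a radial function $\chi\ge0$ in $C_c^\infty(B)$ with $\int\chi|\xi^1|^2>0$. For small $c$, the support of $\chi$ lies in $\Omega(0)$. On this support, $\rho$ is bounded below and $u=c\lambda\xi^1+O(c^2)$. The field $\chi\xi^1$ has angular degree $l$, so it is orthogonal to every spherically symmetric field $u^{\rm s}$. Therefore
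\[
\int\chi\xi^1\cdot(u-u^{\rm s})\,dx\ge\tfrac12c\lambda\int\chi|\xi^1|^2\,dx.
\]
The Cauchy--Schwarz inequality gives the bound in \eqref{NonSph} at $t=0$, with $\epsilon_0$ independent of $\delta$ and $u^{\rm s}$. Translating time by $T^\delta$ completes the proof. \qed

\appendix
\section{Proofs of Lemmas \ref{LemInterp} and \ref{LemGrav}}

\begin{proof}[Proof of Lemma \ref{LemInterp}]
Let $m_1=\|\xi\|_{C^1}$ and $m_0=\|\xi\|_{L^\infty}$, which we may assume positive. There is a ball in $B$ on which $|\xi|\ge m_0/2$, and whose radius and distance to $\partial B$ are both at least $m_0/(Cm_1)$. Since $\rho_0\ge d^\alpha/C$, we get
\[
m_0^2(m_0/m_1)^{3+\alpha}\le C\|\xi\|_{\rho_0}^2.
\]
With $\vartheta=1/(5+\alpha)$, it follows that
\[
\|\xi\|_{\Ca}\le C(m_0m_1)^{1/2}\le Cm_1^{1-\vartheta}\|\xi\|_{\rho_0}^\vartheta.
\]
Young's inequality concludes the proof, as $2/\vartheta=\nu$.
\end{proof}

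\begin{proof}[Proof of Lemma \ref{LemGrav}]
The kernel $\mathsf K$ is analytic away from $0$ and homogeneous of degree $-2$, so $|D^m\mathsf K(z)|\le C^m\,m!\,|z|^{-2-m}$ for $m\ge1$. Let $\Pi=\prod_i\|\xi_i\|_{C^1}$. Since $B$ is convex, the integrand of $G_m$ is bounded by $C^m\Pi|x-y|^{-2}$, and its gradient in $x$ by $C^m\Pi|x-y|^{-3}$. Splitting the integral at $|x-y|=2|x-x'|$ gives
\[
|G_m(x)-G_m(x')|\le C^m\Pi\,|x-x'|\log\frac{4R}{|x-x'|}.
\]
This proves the first bound.

For the second bound, we start from
\[
|G_m(x)|\le C^m\prod_{i\ge2}\|\xi_i\|_{C^1}\int_B\rho_0(y)\frac{|\xi_1(x)-\xi_1(y)|}{|x-y|^3}\,dy.
\]
The region $|x-y|\le Rj^{-\nu}$ contributes at most $Cj^{-\nu}\|\xi_1\|_{C^1}$ to the integral. On the remaining region, the kernel $|x-y|^{-3}$ has $L^1$ norm at most $C\log(2j^\nu)\le Cj$. We bound the numerator by $|\xi_1(x)|+|\xi_1(y)|$ and use Young's convolution inequality. Since $\rho_0$ is bounded, this region contributes at most $Cj\|\xi_1\|_{\rho_0}$ to the norm $\|\cdot\|_{\rho_0}$.
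\end{proof}

\begin{thebibliography}{99}

\bibitem{CFL03} X. Cabr\'e, E. Fontich, R. de la Llave, \emph{The parameterization method for invariant manifolds I}, Indiana Univ. Math. J. 52 (2003).

\bibitem{Cha64} S. Chandrasekhar, \emph{A general variational principle governing the radial and the non-radial oscillations of gaseous masses}, Astrophys. J. 139 (1964).

\bibitem{CS12} D. Coutand, S. Shkoller, \emph{Well-posedness in smooth function spaces for the moving-boundary three-dimensional compressible Euler equations in physical vacuum}, Arch. Ration. Mech. Anal. 206 (2012).

\bibitem{Cow41} T. G. Cowling, \emph{The non-radial oscillations of polytropic stars}, Mon. Not. R. Astron. Soc. 101 (1941).

\bibitem{Eis69} J. Eisenfeld, \emph{A completeness theorem for an integro-differential operator}, J. Math. Anal. Appl. 26 (1969).

\bibitem{GT01} D. Gilbarg, N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.

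\bibitem{Gre00} E. Grenier, \emph{On the nonlinear instability of Euler and Prandtl equations}, Comm. Pure Appl. Math. 53 (2000).

\bibitem{GH03} Y. Guo, H. J. Hwang, \emph{On the dynamical Rayleigh--Taylor instability}, Arch. Ration. Mech. Anal. 167 (2003).

\bibitem{GS95} Y. Guo, W. Strauss, \emph{Instability of periodic BGK equilibria}, Comm. Pure Appl. Math. 48 (1995).

\bibitem{Jan14} J. Jang, \emph{Nonlinear instability theory of Lane--Emden stars}, Comm. Pure Appl. Math. 67 (2014).

\bibitem{JM15} J. Jang, N. Masmoudi, \emph{Well-posedness of compressible Euler equations in a physical vacuum}, Comm. Pure Appl. Math. 68 (2015).

\bibitem{KK67} S. Kaniel, A. Kovetz, \emph{Schwarzschild's criterion for stability}, Phys. Fluids 10 (1967).

\bibitem{LN22} O. Lafitte, T.-T. Nguyễn, \emph{Spectral analysis of the incompressible viscous Rayleigh--Taylor system in $\R^3$}, Water Waves 4 (2022).

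\bibitem{Leb66} N. R. Lebovitz, \emph{On the necessity of Schwarzschild's criterion for stability}, Astrophys. J. 146 (1966).

\bibitem{LWZ26} Z. Lin, Y. Wang, H. Zhu, \emph{Stability of non-isentropic gaseous stars}, arXiv:2609.14250.

\bibitem{LW26} Z. Lin, X. Wu, \emph{On the nonlinear instability of nonrotating stars}, arXiv:2608.08335.

\bibitem{LZ13} Z. Lin, C. Zeng, \emph{Unstable manifolds of Euler equations}, Comm. Pure Appl. Math. 66 (2013).

\bibitem{Lya92} A. M. Lyapunov, \emph{The General Problem of the Stability of Motion}, Kharkov, 1892.

\bibitem{Mak23} T. Makino, \emph{On linear adiabatic perturbations of spherically symmetric gaseous stars governed by the Euler--Poisson equations}, Kyoto J. Math. 63 (2023).

\bibitem{Ngu22} T.-T. Nguyễn, \emph{Linear and nonlinear analysis of the viscous Rayleigh--Taylor system with Navier-slip boundary conditions}, arXiv preprint, April 2022.

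\bibitem{Sch06} K. Schwarzschild, \emph{\"Uber das Gleichgewicht der Sonnenatmosph\"are}, Nachr. Ges. Wiss. G\"ottingen (1906).

\end{thebibliography}

\end{document}
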